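\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\KLP}{\mathrm{KrawtchoukLP}}
\newcommand{\PKLP}{\mathrm{PartialKrawtchoukLP}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\He}{He}

\title{A Power Saving for Linear Codes Beyond the LP Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

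\begin{document}
\maketitle

\begin{abstract}
The best known upper bounds on the rate of binary codes, linear or not, come from Delsarte's linear program. At small relative distance $\delta$ they improve the Hamming bound $1-H(\delta/2)$ by a term of order $\delta^2\log(1/\delta)$. Two LP hierarchies were introduced to obtain better bounds for linear codes. Both are exact at level $n$, but the asymptotic strength of their low levels has remained open.

We prove that for binary linear codes the Hamming bound can be lowered by $\Omega(\delta^{7/4})$, on intervals of distances that occur at every small scale. We also prove that each fixed level of either hierarchy lowers it by only $O(\delta^2\log(1/\delta))$ as $\delta\to0$. The new bound therefore beats every fixed level, and every fixed level has an exponential integrality gap at constant rate. The bound comes from an arithmetic obstruction. The dual weights of a dense packing must oscillate at the angle $\arccos(1-\delta)$, and a linear code cannot do so when this angle narrowly misses a dyadic multiple of $\pi$.
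\end{abstract}

\section{Introduction}

A binary linear code is a subspace $\Cc\le\F_2^n$, and its minimum distance is the least Hamming weight of a nonzero codeword. Let $A_2^\Lin(n,d)$ be the largest size of such a code with minimum distance at least $d$. For $\delta\in(0,1/2)$, the optimal asymptotic rate is
\[
 R_2^\Lin(\delta)=\limsup_{n\to\infty}\frac1n\log_2A_2^\Lin(n,\lfloor\delta n\rfloor).
\]
Its value is not known for any such $\delta$. The Gilbert--Varshamov bound \cite{Gil52,Var57} and the Hamming bound give
$1-H(\delta)\le R_2^\Lin(\delta)\le1-H(\delta/2)$, where $H$ is the binary entropy function.

The strongest upper bounds use Delsarte's linear program \cite{Del73}. The bounds of McEliece, Rodemich, Rumsey and Welch \cite{MRRW77} stood until 2026, when they were improved by OpenAI \cite{OAI26}, by Alrabiah and Guruswami \cite{AG26}, and by Gay, Jeronimo and Liu \cite{GJL26}. Salmon \cite{Sal26} then determined the exact exponent of Delsarte's program. To our knowledge, this exponent is the best upper bound in the literature, also for linear codes.

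At small distances all of these bounds are very close to the Hamming bound. The classical Elias--Bassalygo bound lowers $1-H(\delta/2)$ by a term of order $\delta^2\log(1/\delta)$. Expanding Salmon's formula at $\delta=0$ shows that the optimum of Delsarte's program gives the same order. A larger improvement needs information that this program does not have.

Linearity is a natural source of such information. Coregliano, Jeronimo and Jones \cite{CJJ22} and Loyfer and Linial \cite{LL23} built it into two LP hierarchies, $\KLP(n,d,\ell)$ and $\PKLP(n,d,\ell)$, whose first level is Delsarte's program. Both compute $A_2^\Lin(n,d)$ exactly at level $\ell=n$ \cite{CJJ23}. That paper identifies better bounds on $R_2^\Lin(\delta)$, obtained by analyzing the hierarchies, as the main open direction. Dual solutions at constant levels were later constructed in \cite{CJJLL25}, where they match the first bound of \cite{MRRW77} to leading order at low rate.

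Our first result is a new upper bound for linear codes. It improves the exponent of the correction term from $2$ to $7/4$.

\begin{theorem}\label{thm:upper}
There is an absolute constant $c>0$ with the following property. For all sufficiently small $\delta_1>0$ and all $\kappa\in[\delta_1^{1/4},1]$, the interval $[\delta_1,(1+\kappa)\delta_1]$ contains an interval of positive length on which
\[
 R_2^\Lin(\delta)\le1-H(\delta/2)-c\,\kappa^{3/2}\,\delta^{7/4}.
\]
\end{theorem}

For example, within one percent of any small distance there are distances at which the saving is $\Omega(\delta^{7/4})$. The intervals are explicit, and the theorem follows from a bound at finite blocklength (Theorem~\ref{thm:finite}).

Our second result shows that no fixed level of the hierarchies can prove such a bound. Let $R_\ell(\delta)$ be the smaller of the two rate bounds given by level $\ell$. With $d=\lfloor\delta n\rfloor$, this is
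\[
 R_\ell(\delta)=\liminf_{n\to\infty}\frac1n\log_2\min\bigl\{\val(\KLP(n,d,\ell))^{1/\ell},\ \val(\PKLP(n,d,\ell))\bigr\}.
\]

\begin{theorem}\label{thm:lower}
For every $\ell\ge1$ and all $\delta>0$ sufficiently small in terms of $\ell$,
\[
 R_\ell(\delta)\ge1-H(\delta/2)-31\,\delta^2\log_2(1/\delta).
\]
\end{theorem}

Taking $\kappa=1$ in Theorem~\ref{thm:upper} and comparing the two results gives the following.

\begin{corollary}\label{cor:gap}
There is an absolute constant $c'>0$ such that, for every $\ell\ge1$, there are intervals of distances arbitrarily close to $0$ on which
\[
 R_\ell(\delta)-R_2^\Lin(\delta)\ge c'\delta^{7/4}.
\]
\end{corollary}

Thus, although both hierarchies are complete, no fixed level of either one determines the function $R_2^\Lin$. Earlier lower bounds on Delsarte's program \cite{Sam01,NS05} compare it with the Gilbert--Varshamov bound, so they give an integrality gap only if that bound is close to the truth. Corollary~\ref{cor:gap} needs no such assumption.

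These results have two limitations. The distances in Theorem~\ref{thm:upper} form a sparse set, since the intervals constructed for constant $\kappa$ have relative length of order $\delta^{1/4}$. Also, the saving is of lower order, and the factor of two between the leading terms of the Hamming and Gilbert--Varshamov redundancies remains.

\paragraph{Proof Outline.}
Let $\Cc$ correct $t\approx\delta n/2$ errors. Choose $x$ uniformly from $\Cc^\perp$, and put $\varphi(\alpha)=\E\,e^{i\alpha(n-2|x|)}$. If $\Cc$ were perfect, Lloyd's theorem \cite{Llo57} would place the nonzero dual weights at the zeros of a Krawtchouk polynomial. Near $n/2$ these zeros are almost equally spaced, so $|\varphi|$ would be large at the corresponding angle
\[
 \alpha_0=\arccos(1-2t/n).
\]
We prove a robust form of this statement in Section~\ref{sec:char}. If $|\varphi|$ is exponentially small near $\alpha_0$, then the Hamming bound improves by an exponential factor. This step uses only the moments of the dual weight distribution.

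Linearity enters in Section~\ref{sec:dyadic}. One application of Cauchy--Schwarz over the group $\Cc^\perp$ doubles the angle and discards about half of the coordinates. Suppose that $\alpha_0$ is close, but not too close, to a multiple of $\pi/2^j$. After $j$ steps the angle is small and nonzero modulo $\pi$. At such an angle the characteristic function is small, because the bits of $x$ are $2t$-wise independent. Taking $2^j$ of order $\delta^{-1/2}$ gives the exponent $7/4$.

For Theorem~\ref{thm:lower} we build a nearly perfect solution at level one and multiply it over all the words of a subspace. The resulting function may violate some Fourier constraints. Hypercontractivity shows that the violations are so rare that a small mixture of true codes repairs them.

\medskip
\noindent\textbf{Bibliographic Note:}
The repeated use of Cauchy--Schwarz is that of Gowers' uniformity norms \cite{Gow01}. The appearance of powers of two when Hamming weights are differenced underlies Ward's theory of divisible codes \cite{War90}. Weights modulo an integer under bounded independence are studied in \cite{BHLV19}. Brouwer and Tolhuizen \cite{BT93} used linearity to sharpen the Johnson bound at finite length. Salmon \cite{Sal26} uses subharmonicity of a different transform to bound Delsarte's program from below.

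\section{Preliminaries}

We write $|v|$ for the Hamming weight of $v\in\F_2^n$, and $\chi_\xi(v)=(-1)^{\xi\cdot v}$. For tuples we set $\chi_\xi(x)=\prod_i\chi_{\xi_i}(x_i)$. Fourier transforms are unnormalized, so $\widehat B(\xi)=\sum_vB(v)\chi_\xi(v)$. Given $d$, a subspace is \emph{admissible} if it contains no word of weight in $\{1,\dots,d-1\}$.

We use the unsymmetrized forms of the hierarchies from \cite{CJJ23}. Both have a variable $a_x\ge0$ for each $x\in(\F_2^n)^\ell$. Both require that $a_0=1$, and that $a_x=0$ unless $\Span(x)$ is admissible.
\begin{itemize}
\item $\KLP(n,d,\ell)$ maximizes $\sum_xa_x$, subject to $\sum_xa_x\chi_\xi(x)\ge0$ for all $\xi$.
\item $\PKLP(n,d,\ell)$ maximizes $\sum_va_{(v,0,\dots,0)}$. It requires $a_x$ to depend only on $\Span(x)$. It also requires that, after any subset of the words $x_i$ is fixed, the Fourier transform in the remaining words is nonnegative.
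\end{itemize}
An admissible code $\Cc$ gives the \emph{true solution} $a_x=\one[\Span(x)\subseteq\Cc]$ of both programs.

Let $\beta$ be the law of $X=n-2|x|$ for uniform $x\in\F_2^n$. Its orthonormal polynomials are the normalized Krawtchouk polynomials, given by
\[
 p_k(n-2|x|)=\binom nk^{-1/2}\sum_{|v|=k}\chi_v(x).
\]
They satisfy $p_k(n)^2=\binom nk$ and, for $k<n$,
\begin{equation}\label{eq:rec}
 Xp_k=b_{k+1}p_{k+1}+b_kp_{k-1},\qquad b_k=\sqrt{k(n-k+1)}.
\end{equation}
A probability measure $\mu$ on $[-n,n]$ is \emph{$t$-matching} if its moments agree with those of $\beta$ up to order $2t$. We write $\varphi_\mu(\alpha)=\int e^{i\alpha X}d\mu$, so that $\varphi_\beta(\alpha)=\cos^n\alpha$.

If a linear code $\Cc$ has minimum distance greater than $2t$, then any $2t$ bits of a uniform $x\in\Cc^\perp$ are independent and uniform. The law $\mu_\Cc$ of $n-2|x|$ is therefore $t$-matching, and $\mu_\Cc(\{n\})=|\Cc|/2^n$.

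We need three classical facts.

\begin{fact}[Two-constants theorem, see \cite{Ran95}]\label{fact:two}
Let $f$ be holomorphic on the upper half-plane with $|f|\le1$. Suppose that $\limsup|f|\le e^{-E}$ at every point of $(-h,h)$. Then
\[
 \ln|f(w)|\le-\frac E\pi\int_{-h}^h\frac{\Imm w}{|w-s|^2}\,ds.
\]
\end{fact}

\begin{fact}[Hypercontractivity \cite{Bon70}]\label{fact:hyp}
Let $F(\eta)=\sum_{y\in\F_2^N}f(y)\chi_\eta(y)$ with $f$ real, and let $p\ge2$. Then
$(\E_\eta|F(\eta)|^p)^{2/p}\le\sum_y(p-1)^{|y|}f(y)^2$.
\end{fact}

\begin{fact}[Gauss--Hermite quadrature, see \cite{Sze75}]\label{fact:gauss}
Let $\gamma$ be the standard Gaussian measure, and let
\[
 \He_k(\zeta)=\sum_{w+2l=k}\frac{(-1)^lk!}{l!\,2^l\,w!}\,\zeta^w.
\]
The polynomials $\He_k/\sqrt{k!}$ are orthonormal in $L^2(\gamma)$. The zeros $\zeta_1,\dots,\zeta_N$ of $\He_N$ are simple, symmetric about $0$, and lie in $[-2\sqrt N,2\sqrt N]$. Let $\omega_k$ be the squared $L^2(\gamma)$ norm of the Lagrange basis polynomial of $\zeta_k$. Then $\sum_k\omega_kf(\zeta_k)\le\int f\,d\gamma$ whenever $f^{(2N)}\ge0$ on the real line.
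\end{fact}

\section{A Power Saving for Linear Codes}

Throughout this section $1\le t\le n/2$, and
\[
 \alpha_0=\alpha_0(n,t)=\arccos(1-2t/n)=2\arcsin\sqrt{t/n}.
\]
Note that $2\sqrt{t/n}\le\alpha_0\le\pi/2$.

\subsection{A Characteristic Function Formulation}\label{sec:char}

We first show that the moments of $\mu$ control $\varphi_\mu$ at all angles below $\alpha_0$.

\begin{lemma}\label{lem:low}
If $\mu$ is $t$-matching and $0\le\alpha\le\alpha_0$, then
\[
 |\varphi_\mu(\alpha)-\cos^n\alpha|\le8n^2e^{-n(\alpha_0-\alpha)^2/8}.
\]
\end{lemma}

\begin{proof}
On the support of $\beta$ we have $e^{i\theta X}=\sum_kc_k(\theta)p_k(X)$, where
\[
 c_k(\theta)=\binom nk^{1/2}(\cos\theta)^{n-k}(i\sin\theta)^k.
\]
These coefficients satisfy $c_k'=i(b_kc_{k-1}+b_{k+1}c_{k+1})$. Let $G_\theta=\sum_{k<t}c_k(\theta)p_k$. Then $G_0=1$, and \eqref{eq:rec} gives the polynomial identity
\[
 \partial_\theta G_\theta-iXG_\theta=ib_t\,(c_tp_{t-1}-c_{t-1}p_t).
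\]
Let $\nu$ be $\mu$ or $\beta$. The polynomials $p_0,\dots,p_t$ are orthonormal in $L^2(\nu)$. Integrating the derivative of $e^{-i\theta X}G_\theta$ therefore gives
\begin{equation}\label{eq:duhamel}
 \|e^{i\theta X}-G_\theta\|_{L^2(\nu)}\le n\int_0^\theta\bigl(|c_{t-1}(s)|+|c_t(s)|\bigr)\,ds.
\end{equation}

Put $\theta_0=\alpha_0/2$. The numbers $|c_k(\theta_0)|^2$ form the binomial distribution with mean $t$. They are at least $1/(2n+2)$ at $k=t-1$ and at $k=t$. For $0\le s\le\theta_0$,
\[
 \sum_k|c_k(s)|\,|c_k(\theta_0)|=\cos^n(\theta_0-s)\le e^{-n(\theta_0-s)^2/2}.
\]
Hence, for $0\le\theta\le\theta_0<1$, the right side of \eqref{eq:duhamel} is at most $2n^2e^{-n(\theta_0-\theta)^2/2}$.

Since $\|G_\theta\|_{L^2(\nu)}\le1$, the integrals of $e^{2i\theta X}$ and $G_\theta^2$ against $\nu$ differ by at most twice this amount. Finally, $G_\theta^2$ has the same integral against $\mu$ and $\beta$. Taking $\theta=\alpha/2$ proves the lemma.
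\end{proof}

The Hamming bound is the inequality $\binom nt\mu(\{n\})\le\int p_t^2\,d\mu=1$. The next proposition improves it when $\varphi_\mu$ remains small slightly beyond the range covered by Lemma~\ref{lem:low}.

\begin{proposition}\label{prop:transfer}
Let $t\le n/120$, let $0<\rho\le\sqrt{t/n}$, and let $\mu$ be $t$-matching. Suppose that
\begin{equation}\label{eq:window}
 |\varphi_\mu(\alpha)-\cos^n\alpha|\le11n^2e^{-n\rho^2/64}\qquad\text{whenever }|\alpha-\alpha_0|\le\rho/2.
\end{equation}
Then
\[
 \binom nt\mu(\{n\})\le70n^3\exp\bigl(-10^{-8}\rho^3n^{3/2}t^{-1/2}\bigr).
\]
\end{proposition}

\begin{proof}
Put $h=n\rho/128$. If $h<1$, then $\rho^3n^{3/2}t^{-1/2}\le n\rho<128$, and the Hamming bound suffices. So assume $h\ge1$. For nonreal $z$ define
\[
 \Psi(z)=\int\frac{p_t(X)^2}{X-z}\,d(\mu-\beta)(X)=p_t(z)^2\int\frac{d(\mu-\beta)(X)}{X-z}.
\]
The two expressions agree because $(p_t(X)^2-p_t(z)^2)/(X-z)$ is a polynomial in $X$ of degree $2t-1$. Both $p_t^2\mu$ and $p_t^2\beta$ are probability measures, so the first expression gives $|\Psi(z)|\le2$ for $\Imm z\ge h$.

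\medskip\noindent\emph{Step 1: $\Psi$ is small on a short segment.}
We claim that
\begin{equation}\label{eq:growth}
 |p_t(iy)|^2\le e^{\alpha_0y}\qquad(y>0).
\end{equation}
Write $p_k(iy)=i^kq_k$ and $s_k=y/(2b_k)$. By \eqref{eq:rec},
\[
 q_{k+1}=2s_{k+1}q_k+(b_k/b_{k+1})\,q_{k-1}.
\]
The numbers $b_1,\dots,b_t$ increase, and $2s+e^{-s}\le e^s$ for $s\ge0$. Induction gives $0\le q_k\le e^{s_1+\dots+s_k}$ for $k\le t$. Now \eqref{eq:growth} follows from
\[
 \sum_{k=1}^t\frac1{b_k}\le\int_0^t\frac{ds}{\sqrt{s(n-s)}}=\alpha_0.
\]

We use the identity $1/(X-iy)=i\int_0^\infty e^{-\alpha y}e^{-i\alpha X}d\alpha$ in the second expression for $\Psi$. Together with \eqref{eq:growth}, it gives
\[
 |\Psi(iy)|\le\int_0^\infty e^{(\alpha_0-\alpha)y}\,|\varphi_\mu(\alpha)-\cos^n\alpha|\,d\alpha.
\]
Let $h\le y\le2h$, and split the integral according to $u=\alpha_0-\alpha$.
\begin{itemize}
\item If $u\ge\rho/2$, then $y\le nu/32$. By Lemma~\ref{lem:low}, the integrand is at most $8n^2e^{-3n\rho^2/128}$. This range has length at most $\pi/2$.
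\item If $|u|\le\rho/2$, then \eqref{eq:window} bounds the integrand by $11n^2e^{-n\rho^2/128}$. This range has length at most $1$.
\item The range $u\le-\rho/2$ contributes at most $(2/y)e^{-\rho y/2}\le2e^{-n\rho^2/256}$.
\end{itemize}
Thus $|\Psi|\le30n^2e^{-E}$ on the segment $[ih,2ih]$, where $E=n\rho^2/256$.

\medskip\noindent\emph{Step 2: $\Psi$ is small on a large circle.}
Let $Y=20\sqrt{nt}$, so that $h\le Y/2560$ and $Y\le2n$. Let $\Gamma$ be the circle $|z-iY|=Y/2$. The map
\[
 w=\sqrt{(z-ih)^2+h^2}
\]
takes $\{\Imm z>h\}\setminus[ih,2ih]$ conformally onto the upper half-plane. The two sides of the slit go to $[-h,h]$.

For $z\in\Gamma$ we have $|w+(z-ih)|\ge\Imm z-h\ge h$. Hence $|w-(z-ih)|\le h$ and $|w-z|\le2h$. It follows that $\Imm w\ge Y/3$, and that $|w-s|\le2Y$ for $s\in[-h,h]$. Fact~\ref{fact:two}, applied to $\Psi/(30n^2)$ as a function of $w$, now gives
\begin{equation}\label{eq:circle}
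 |\Psi|\le30n^2e^{-E'}\ \text{ on }\Gamma,\qquad
 E'=\frac{Eh}{20Y}=\frac{\rho^3n^{3/2}t^{-1/2}}{256\cdot128\cdot400}.
\end{equation}
By conjugation, the same bound holds on the reflected circle $\overline\Gamma$.

\medskip\noindent\emph{Step 3: a test function.}
Let $m=\lfloor E'/4\rfloor$, and note that $m\le n\rho^2\le t$. Put
\[
 \psi(z)=\Bigl(\frac{z^2}{z^2+Y^2}\Bigr)^m.
\]
The function $\psi-1$ is the sum of its principal parts at $\pm iY$. So, for real $X$,
\[
 \psi(X)-1=\frac1{2\pi i}\oint_{\Gamma\cup\overline\Gamma}\frac{\psi(z)}{X-z}\,dz,
\]
with both circles oriented counterclockwise. On these circles $|\psi|\le3^m$. Integrating against $p_t^2(\mu-\beta)$, which has total mass zero, and using \eqref{eq:circle}, we obtain
\[
 \Bigl|\int\psi\,p_t^2\,d(\mu-\beta)\Bigr|\le60n^3\,3^me^{-E'}.
\]

By \eqref{eq:rec}, multiplication by $X$ increases the $L^2(\beta)$ norm of a polynomial of degree less than $2t$ by a factor of at most $2\sqrt{2tn}$. Therefore
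\[
 \int\psi\,p_t^2\,d\beta\le Y^{-2m}\|X^mp_t\|_{L^2(\beta)}^2\le50^{-m}.
\]
Finally, $\psi\ge0$ on the real line, and $\psi(n)=(1+400t/n)^{-m}\ge5^{-m}$. Hence
\[
 \binom nt\mu(\{n\})\le5^m\int\psi\,p_t^2\,d\mu\le10^{-m}+60n^3\,15^me^{-E'}\le70n^3e^{-E'/4}.
\]
Since $4\cdot256\cdot128\cdot400<10^8$, this proves the proposition.
\end{proof}

\subsection{Decay Near Dyadic Angles}\label{sec:dyadic}

The next lemma is the only step that needs more than the moments of $\mu_\Cc$.

\begin{lemma}\label{lem:dyadic}
Let $\Cc\le\F_2^n$ have minimum distance greater than $2t$. Let $j\ge0$ be an integer with $2^j\le n/(120t)$, and let $\sigma=\dist(\alpha,\pi2^{-j}\Z)$. If $2^j\sigma^2\le t/(2n)$, then
\[
 |\varphi_{\mu_\Cc}(\alpha)|\le10n^2e^{-n\sigma^2/16}.
\]
\end{lemma}

\begin{proof}
For $S\subseteq[n]$, define
\[
 f_S(\alpha)=\E_{x\in\Cc^\perp}\exp\Bigl(i\alpha\sum_{k\in S}(-1)^{x_k}\Bigr).
\]
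If $x$ and $y$ are independent and uniform in $\Cc^\perp$, then so are $x$ and $x+y$. Moreover, $(-1)^{x_k}-(-1)^{x_k+y_k}$ equals $2(-1)^{x_k}$ when $y_k=1$ and vanishes otherwise. Therefore
\[
 |f_S(\alpha)|^2=\E_{y\in\Cc^\perp}\,f_{S\cap\supp(y)}(2\alpha).
\]
We apply this identity $j$ times, using Cauchy--Schwarz between the applications. Since $|f_S|$ is even and $\pi$-periodic, the result is
\begin{equation}\label{eq:gowers}
 |\varphi_{\mu_\Cc}(\alpha)|^{2^j}\le\E_S|f_S(2^j\alpha)|=\E_S|f_S(2^j\sigma)|.
\end{equation}
Here $S$ is the intersection of the supports of $j$ independent uniform words of $\Cc^\perp$.

The events $k\in S$ are $2t$-wise independent, each of probability $2^{-j}$. So $s=|S|$ has the same $2t$-th central moment as a binomial variable $Z$ with mean $\bar s=n2^{-j}\ge120t$. For $0<\lambda\le1$ we have $\E\cosh(\lambda(Z-\bar s))\le e^{\lambda^2\bar s}$. Taking $\lambda^2=t/\bar s$ gives
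\[
 \E(s-\bar s)^{2t}\le(2t)!\,\lambda^{-2t}e^t\le(4et\bar s)^t.
\]
By Markov's inequality,
\[
 \Pr\bigl[|s-\bar s|>\bar s/2\bigr]\le(16e/120)^t\le e^{-t}.
\]

Now suppose that $\bar s/2\le s\le2\bar s$, and put $\theta=2^j\sigma$. Then $s\theta^2\le t$, so $\theta\le\alpha_0(s,t)/2$. The law of $\sum_{k\in S}(-1)^{x_k}$ is $t$-matching for the length $s$, and $s\ge2t$. Lemma~\ref{lem:low} at length $s$ gives
\[
 |f_S(\theta)|\le\cos^s\theta+8n^2e^{-s\theta^2/8}\le9n^2e^{-n2^j\sigma^2/16}.
\]
Since $n2^j\sigma^2\le t$, the right side of \eqref{eq:gowers} is at most $10n^2e^{-n2^j\sigma^2/16}$. Taking $2^j$-th roots finishes the proof.
\end{proof}

\subsection{Upper Bound Proof}

We can now state and prove the bound at finite blocklength.

\begin{theorem}\label{thm:finite}
Let $t\ge1$ and $j\ge0$ be integers with $2^j\le n/(120t)$, and let
\[
 \rho=\dist\bigl(\arccos(1-2t/n),\ \pi2^{-j}\Z\bigr).
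\]
If $2^j\rho^2\le t/(5n)$, then
\[
 A_2^\Lin(n,2t+1)\le70n^3\exp\bigl(-10^{-8}\rho^3n^{3/2}t^{-1/2}\bigr)\cdot\frac{2^n}{\binom nt}.
\]
\end{theorem}

\begin{proof}
The case $\rho=0$ follows from the Hamming bound, so assume $\rho>0$. Let $\Cc$ be a linear code of minimum distance greater than $2t$, and let $|\alpha-\alpha_0|\le\rho/2$. Then $\sigma=\dist(\alpha,\pi2^{-j}\Z)$ lies in $[\rho/2,3\rho/2]$, so $2^j\sigma^2\le t/(2n)$. By Lemma~\ref{lem:dyadic},
\[
 |\varphi_{\mu_\Cc}(\alpha)|\le10n^2e^{-n\rho^2/64}.
\]
Also $|\cos\alpha|^n\le e^{-n\sigma^2/2}$, because $\dist(\alpha,\pi\Z)\ge\sigma$. Thus \eqref{eq:window} holds, and Proposition~\ref{prop:transfer} applies to $\mu_\Cc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Write $\alpha(\delta)=\arccos(1-\delta)$ and $\rho=\dist(\alpha(\delta),\pi2^{-j}\Z)$. Apply Theorem~\ref{thm:finite} with $t=\lfloor(\lfloor\delta n\rfloor-1)/2\rfloor$, and let $n\to\infty$. This shows that if $2^j<1/(60\delta)$ and $2^j\rho^2<\delta/10$, then
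\begin{equation}\label{eq:explicit}
 R_2^\Lin(\delta)\le1-H(\delta/2)-10^{-8}\rho^3/\sqrt\delta.
\end{equation}

Let $I=[\delta_1,(1+\kappa)\delta_1]$. On $I$ we have $\alpha'\ge1/(2\sqrt{\delta_1})$, so $\alpha(I)$ has length at least $\kappa\sqrt{\delta_1}/2$. Choose $j$ with
\[
 \kappa\sqrt{\delta_1}/32<2^{-j}\le\kappa\sqrt{\delta_1}/16.
\]
Then $\alpha(I)$ contains $[\pi k2^{-j},\pi(k+1)2^{-j}]$ for some integer $k$. For small $\delta_1$ we also have $2^j<32\delta_1^{-3/4}<1/(60\delta)$ on $I$.

Put $\rho_1=\frac14\sqrt{2^{-j}\delta_1}$, which is at most $2^{-j}$. Consider the interval of those $\delta\in I$ for which
\[
 \alpha(\delta)-\pi k2^{-j}\in[\rho_1/2,\rho_1].
\]
On this interval $\rho_1/2\le\rho\le\rho_1$, and hence $2^j\rho^2\le\delta_1/16<\delta/10$. So \eqref{eq:explicit} applies, with
\[
 \rho^3/\sqrt\delta=\Omega(2^{-3j/2}\delta_1)=\Omega(\kappa^{3/2}\delta^{7/4}).\qedhere
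\]
\end{proof}

\section{Integrality Gaps of the Krawtchouk Hierarchies}

We now prove Theorem~\ref{thm:lower}. Throughout this section $\ell$ is fixed, $\delta\le1/50$ is sufficiently small in terms of $\ell$, and $n$ is sufficiently large in terms of both. Set
\[
 d=\lfloor\delta n\rfloor,\qquad\tau=2\sqrt{d/n},\qquad M=(2en/d)^{d/2}\,e^{30\delta^2n\ln(1/\delta)}.
\]
Since $H(\delta/2)\ge\frac\delta2\log_2\frac{2e}\delta-\frac{\delta^2}4\log_2e$, we have
\begin{equation}\label{eq:M}
 \tfrac1n\log_2M\le H(\delta/2)+31\delta^2\log_2(1/\delta)+o(1).
\end{equation}
We will also use three simple observations. First, $M\tau^d=e^{O(d)}$. Second, at most $(en/d)^d\le M^2$ words have weight less than $d$. Third, $M\ge\delta^{-d/2}$, so a factor $e^{O_\ell(d)}$ is smaller than any fixed positive power of $M$ once $\delta$ is small.

\subsection{A Solution at Level One}

We start with a substitute for the indicator of the Hamming ball that has a small Fourier transform.

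\begin{lemma}\label{lem:B}
There is a function $B\colon\F_2^n\to[-1,1]$ such that
\begin{enumerate}
\item $B(v)=1$ whenever $|v|<d$;
\item $|B(v)|\le M\tau^{|v|}$ for all $v$;
\item $|\widehat B(\xi)|\le M$ for all $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=\lceil40\delta^2n\rceil$ and $N=d+m\le2d$. With $\zeta_k$ as in Fact~\ref{fact:gauss}, put $z_k=i\zeta_k/\sqrt{2n}$. Then $|z_k|\le\tau$. The $z_k$ are distinct, so there are unique $\lambda_1,\dots,\lambda_N$ for which the sequence $B_w=\sum_k\lambda_kz_k^w$ satisfies
\[
 B_w=\one[w<d]\qquad(0\le w<N).
\]
We set $B(v)=B_{|v|}$, which gives the first property.

To see that $B$ takes values in $[-1,1]$, put
\[
 u(y)=\sum_{w<d}y^w,\qquad Q(y)=\prod_k(1-z_ky)=\prod_{\zeta_k>0}\Bigl(1+\frac{\zeta_k^2y^2}{2n}\Bigr).
\]
The series $Q(y)\sum_wB_wy^w$ is a polynomial of degree less than $N$, and it agrees with $Qu$ modulo $y^N$. Hence
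\[
 \sum_wB_wy^w=u-(Qu)_{\ge N}/Q,
\]
where the subscript selects the terms of degree at least $N$. In particular, every $B_w$ is real.

Let $\Lambda=\sum_{\zeta_k>0}\zeta_k^2/(2n)$, so that $\Lambda\le N^2/n\le4\delta^2n$. The coefficients of $1/Q$ have absolute sum at most $e^{2\Lambda}$. Only terms of $Q$ of degree greater than $m$ contribute to $(Qu)_{\ge N}$, so its coefficients sum to at most $d2^{-m}Q(2)\le d2^{-m}e^{4\Lambda}$. Thus $|B_w|\le d2^{-m}e^{6\Lambda}\le1$ for $w\ge N$.

Next, we have
\[
 \widehat B(\xi)=\sum_k\lambda_k(1+z_k)^{n-|\xi|}(1-z_k)^{|\xi|},\qquad|1\pm z_k|^n\le e^{\zeta_k^2/4}.
\]
The remaining two properties will therefore follow from
\begin{equation}\label{eq:lambda}
 \sum_k|\lambda_k|\,e^{\zeta_k^2/4}\le M.
\end{equation}

Consider the functional $L(P)=\sum_k\lambda_kP(\zeta_k)$ on polynomials of degree less than $N$. It satisfies $|L(\zeta^w)|=(2n)^{w/2}\one[w<d]$. For $k<N$, Fact~\ref{fact:gauss} gives
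\[
 \frac{|L(\He_k)|}{\sqrt{k!}}\le\sum_{\substack{w+2l=k\\w<d}}\frac{(2n)^{w/2}}{\sqrt{w!}}\cdot\frac{(N/2)^l}{l!}.
\]
Put $s=d/(2n)$. In each term, the first factor is at most $(2en/d)^{d/2}s^{(d-w)/2}$, and the second is at most $s^{-l}e^{sN/2}$. Since $2l\le m+d-w$, each term is at most
\[
 M_0=(2en/d)^{d/2}\,s^{-m/2}\,e^{sN/2}.
\]
So $L$ has norm at most $N^{3/2}M_0$ with respect to $L^2(\gamma)$. Applying $L$ to the Lagrange basis gives $|\lambda_k|\le N^{3/2}M_0\sqrt{\omega_k}$.

All even derivatives of $e^{(1-1/N)\zeta^2/2}$ are nonnegative, and $\zeta_k^2\le4N$. By Fact~\ref{fact:gauss},
\[
 \sum_k\omega_ke^{\zeta_k^2/2}\le e^2\int e^{(1-1/N)\zeta^2/2}\,d\gamma=e^2\sqrt N.
\]
By Cauchy--Schwarz, the left side of \eqref{eq:lambda} is at most $eN^{9/4}M_0$. This is at most $M$, because $s^{-m/2}e^{sN/2}\le\exp\bigl(\delta^2n(20\ln(2/\delta)+1)+o(n)\bigr)$ and $\delta\le1/50$.
\end{proof}

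The function $\one[v=0]+(1-B(v))/M$ is feasible for Delsarte's program and has value at least $2^n/M$. This already proves Theorem~\ref{thm:lower} for $\ell=1$.

\subsection{A Subspace Formulation}

Let $K=4^{2^\ell}$ and $\varepsilon=1/(KM)$. For each subspace $S\le\F_2^n$ of dimension at most $\ell$, define
\[
 a(S)=\varepsilon^{\dim S}\prod_{v\in S\setminus\{0\}}\bigl(1-B(v)\bigr).
\]
Then $a(\{0\})=1$ and $0\le a\le2^{2^\ell}$, and $a$ vanishes on subspaces that are not admissible.

For any function $g$ on such subspaces, any $1\le k\le\ell$, and any subspace $T$ with $\dim T\le\ell-k$, put
\[
 \widehat g_T(\xi)=\sum_{x\in(\F_2^n)^k}g\bigl(T+\Span(x)\bigr)\chi_\xi(x),\qquad\xi\in(\F_2^n)^k.
\]
If $g$ and all these sums are nonnegative, then $x\mapsto g(\Span(x))$ satisfies the Fourier constraints of both hierarchies.

Expanding the product in $a$ produces terms in which $B$ is evaluated at linearly dependent words. We estimate these terms first. For $1\le m\le\ell$, an \emph{$m$-pattern} $P$ is a nonempty list of at most $2^\ell$ pairs $(J,c)$, where $\varnothing\ne J\subseteq[m]$ and $c\in\F_2^n$. We require that $|c|\ge d$ whenever $|J|=1$. For $\eta\in(\F_2^n)^m$, let
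\[
 F_P(\eta)=M^{-m}\sum_{y\in(\F_2^n)^m}\chi_\eta(y)\prod_{i=1}^mB(y_i)\prod_{(J,c)\in P}B\Bigl(c+\sum_{i\in J}y_i\Bigr).
\]

\begin{lemma}\label{lem:pattern}
Let $p=100\cdot2^\ell$. For each $m$, summing over all $m$-patterns gives
\[
 \sum_P\E_\eta|F_P(\eta)|^p\le M^{-p/20}.
\]
\end{lemma}

\begin{proof}
Fix $P$, and choose $(J,c)\in P$ with $|c|$ largest. We apply Fact~\ref{fact:hyp} with three estimates from Lemma~\ref{lem:B}:
\begin{itemize}
\item $B(v)^2\le M\tau^{|v|}$ for the words $y_i$ with $i\in J$, and for the word $c+\sum_{i\in J}y_i$;
\item $B(v)^2\le M^2\tau^{2|v|}$ for the words $y_i$ with $i\notin J$;
\item $B(v)^2\le1$ for all other factors.
\end{itemize}
The resulting sum over $y$ is a product over the $n$ coordinates. At a coordinate where $c$ is $0$, every nonzero column of $y$ carries at least two factors of $\tau$. At a coordinate where $c$ is $1$, every column carries at least one. With $q=(2p)^\ell$, this gives
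\[
 \bigl(\E|F_P|^p\bigr)^{2/p}\le M^{1-|J|}(1+q\tau^2)^n(q\tau)^{|c|}\le M^{1-|J|}e^{4qd}\tau^{|c|/2},
\]
where the last step uses that $\delta$ is small.

If $|J|\ge2$, then $M^{1-|J|}\le M^{-1}$. If $|J|=1$, then $\tau^{|c|/4}\le\tau^{d/4}=M^{-1/4}e^{O(d)}$. In both cases the bound is at most $M^{-1/5}\tau^{|c|/4}$. By the choice of $c$, and since $p/8\ge2\cdot2^\ell$,
\[
 \E|F_P|^p\le M^{-p/10}\prod_{(J',c')\in P}\tau^{2|c'|}.
\]
Summing over each $c'$ contributes a factor of at most $(1+\tau^2)^n\le e^{4d}$. There are $O_\ell(1)$ choices for the sets $J'$. The total is therefore at most $e^{O_\ell(d)}M^{-p/10}\le M^{-p/20}$.
\end{proof}

We can now bound the violations of the Fourier constraints, uniformly in $T$.

\begin{lemma}\label{lem:deficit}
For $1\le k\le\ell$, there is a function $D_k\ge0$ on $(\F_2^n)^k$ such that
\[
 \E_\xi D_k(\xi)=O_\ell(M^{-p/20})\qquad\text{and}\qquad\widehat a_T(\xi)\ge-D_k(\xi)\ \text{ for all }T\text{ and }\xi.
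\]
Moreover, $\widehat a_T(\xi)=0$ unless $T$ is admissible and every $\xi_i$ is orthogonal to $T$.
\end{lemma}

\begin{proof}
The last assertion holds because $a$ vanishes on nonadmissible subspaces and $T+\Span(x)$ is unchanged when an element of $T$ is added to $x_i$. So assume that $T$ is admissible and that every $\xi_i$ is orthogonal to $T$.

View $x$ as a linear map $\F_2^k\to\F_2^n$, and $\xi$ as an element of $\F_2^k\otimes\F_2^n$. For any basis $u_1,\dots,u_k$ of $\F_2^k$, write $\xi=\sum_iu_i\otimes\eta_i$. Then $\chi_\xi(x)=\prod_i\chi_{\eta_i}(x(u_i))$, and every $\eta_i$ is orthogonal to $T$.

Fix a complement $W^c$ for each subspace $W\le\F_2^k$. We have
\begin{equation}\label{eq:expand}
 a\bigl(T+\Span(x)\bigr)=a(T)\sum_W\varepsilon^{k-\dim W}\,\one[x(W)\subseteq T]\prod_{\substack{u\in W^c\setminus\{0\}\\c\in T}}\bigl(1-B(x(u)+c)\bigr).
\end{equation}
Indeed, the term $W=x^{-1}(T)$ gives the left side. For every smaller $W$, the product contains the factor $1-B(0)=0$.

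Expand the product in \eqref{eq:expand} over subsets $\mathcal U\subseteq(W^c\setminus\{0\})\times T$. Each such subset has at most $2^\ell$ elements, and there are at most $K$ pairs $(W,\mathcal U)$. For a given pair, choose $(u_1,c_1),\dots,(u_m,c_m)\in\mathcal U$ such that $u_1,\dots,u_m$ is a basis for the span of the first components of $\mathcal U$. Put
\[
 V=W\oplus\Span(u_1,\dots,u_m).
\]
Extend $u_1,\dots,u_m$ by a basis of $W$, and then to a basis of $\F_2^k$. We multiply the term by $\chi_\xi(x)$ and sum over the values of $x$ on this basis.
\begin{itemize}
\item The basis vectors of $W$ contribute $|T|^{\dim W}$.
\item The basis vectors outside $V$ contribute $2^{n(k-\dim V)}\,\one[\xi\in V\otimes\F_2^n]$.
\item For $u_1,\dots,u_m$, substitute $y_i=x(u_i)+c_i$. Each remaining element of $\mathcal U$ gives a factor $B(c+\sum_{i\in J}y_i)$ with $J\ne\varnothing$ and $c\in T$. If $|J|=1$, then $c\ne0$, and hence $|c|\ge d$. So $\varepsilon^m$ times the sum over $y$ equals $\prod_{i\le m}\varepsilon\widehat B(\eta_i)$ if $|\mathcal U|=m$. Otherwise it equals $K^{-m}F_P(\eta_1,\dots,\eta_m)$ for some $m$-pattern $P$.
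\end{itemize}
Collecting terms according to $V$, we obtain
\[
 \widehat a_T(\xi)=a(T)\sum_{V:\ \xi\in V\otimes\F_2^n}(\varepsilon2^n)^{k-\dim V}\,|T|^{\dim V}\,\Phi_V.
\]
Here $\Phi_V$ is the sum of $1$, which comes from $(W,\mathcal U)=(V,\varnothing)$, and at most $K$ further terms. Each further term has absolute value at most $1/K$ or at most $|F_P|/K$.

For $\xi\in V\otimes\F_2^n$, let $G_V(\xi)$ be the sum of $|F_P(\eta_1,\dots,\eta_m)|^p$ over all ordered bases of $V$, all $1\le m\le\dim V$, and all $m$-patterns $P$. The $\eta_i$ are the coordinates of $\xi$ in the chosen basis. Since $|F_P|\le1+|F_P|^p$, we have $\Phi_V\ge-G_V(\xi)$. The function $G_V$ does not depend on $T$, so we may take
\[
 D_k(\xi)=2^{2^\ell+\ell^2}\sum_{V:\ \xi\in V\otimes\F_2^n}2^{n(k-\dim V)}\,G_V(\xi).
\]
A uniform $\xi$ lies in $V\otimes\F_2^n$ with probability $2^{-n(k-\dim V)}$. Given this event, its coordinates in any basis of $V$ are independent and uniform. Lemma~\ref{lem:pattern} now gives the bound on $\E D_k$.
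\end{proof}

\subsection{Integrality Gap Proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We repair $a$ by adding true solutions. Let $r=\lceil\log_2(2M^2)\rceil$, and let $\Theta$ be a uniformly random binary $r\times n$ matrix. For $\xi\in(\F_2^n)^k$, define
\[
 \Cc_\xi=\Span(\xi)^\perp\cap\ker\Theta,\qquad g^\xi(S)=\Pr\bigl[\Cc_\xi\text{ is admissible and }S\subseteq\Cc_\xi\bigr].
\]
The function $g^\xi$ is a nonnegative combination of true solutions. It therefore vanishes on nonadmissible subspaces, and all its partial Fourier transforms are nonnegative.

Let $T$ be admissible and orthogonal to $\Span(\xi)$, with $\dim T\le\ell-k$. Then $T\subseteq\Cc_\xi$ with probability at least $2^{-r\ell}$. A nonzero word of weight less than $d$ lies outside $T$. So, conditioned on $T\subseteq\Cc_\xi$, it belongs to $\ker\Theta$ with probability $2^{-r}$. By a union bound, $\Cc_\xi$ is admissible with conditional probability at least $1/2$. Since $|\Cc_\xi|\ge2^{n-r-\ell}$, it follows that
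\begin{equation}\label{eq:repair}
 \widehat{g^\xi}_T(\xi)\ge\tfrac12\,2^{-r\ell}\,2^{(n-r-\ell)k}\ge2^{nk}/Z,\qquad
 Z=2^{1+2r\ell+\ell^2}=O_\ell(M^{4\ell}).
\end{equation}

Now put
\[
 a'=a+Z\sum_{k=1}^\ell2^{-nk}\sum_{\xi\in(\F_2^n)^k}D_k(\xi)\,g^\xi.
\]
Then $a'\ge a\ge0$, and $a'$ vanishes on nonadmissible subspaces. By Lemma~\ref{lem:deficit} and \eqref{eq:repair}, every $\widehat{a'}_T(\xi)$ is nonnegative. Since $p/20>4\ell$, we also have
\[
 1\le a'(\{0\})\le1+O_\ell(M^{4\ell-p/20})\le2.
\]
Thus $x\mapsto a'(\Span(x))/a'(\{0\})$ is feasible for both programs, and it is at least $a(\Span(x))/2$.

For a $1-o(1)$ fraction of the tuples $x\in(\F_2^n)^\ell$, the words $x_i$ are linearly independent and every nonzero word in their span has weight at least $n/3$. On such words $|B|\le M\tau^{n/3}=o(1)$, so $a(\Span(x))=(1+o(1))\varepsilon^\ell$. In the same way, $a(\Span(v))=(1+o(1))\varepsilon$ for a $1-o(1)$ fraction of the words $v$. Therefore
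\[
 \val(\KLP(n,d,\ell))\ge\tfrac13(\varepsilon2^n)^\ell,\qquad\val(\PKLP(n,d,\ell))\ge\tfrac13\,\varepsilon2^n.
\]
Since $\varepsilon=1/(KM)$, the theorem follows from \eqref{eq:M}.
\end{proof}

\section{Conclusion}

We showed that, on intervals of distances at every small scale, binary linear codes lie below the Hamming bound by $\Omega(\delta^{7/4})$. Each fixed level of the two LP hierarchies certifies only $O(\delta^2\log(1/\delta))$. The hierarchies are exact at level $n$, but no fixed level captures the constraint in Lemma~\ref{lem:dyadic}, which comes from Cauchy--Schwarz on about $\frac12\log_2(1/\delta)$ random dual codewords.

Several questions remain. We do not know whether a power saving holds at every small $\delta$, or whether it holds for nonlinear codes. By Proposition~\ref{prop:transfer}, any sufficiently strong decay estimate for $\varphi_{\mu_\Cc}$ near $\alpha_0$ would extend the bound to further distances. The range of $\delta$ in Theorem~\ref{thm:lower} shrinks as $\ell$ grows, so it is also open whether $R_\ell(\delta)$ tends to $R_2^\Lin(\delta)$ for fixed $\delta$ as $\ell\to\infty$.

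\end{document}
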